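\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate,algorithm,algorithmic}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Diag}{Diag}

\begin{document}

\title{Accelerating the Computation of John Ellipsoids, Channel Capacities and Lewis Weights via Weighted Regret and Lookahead}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The John ellipsoid of a symmetric polytope given by $n$ constraints in $\R^d$, or equivalently a D-optimal design, can be approximated to accuracy $\epsilon$ with $O(\epsilon^{-1}\log(n/d))$ leverage score computations. To our knowledge, it has remained open whether this rate can be accelerated without paying a polynomial factor in the dimension. We show that $O(\epsilon^{-1/2}\log(en/(d\epsilon)))$ computations suffice. We also show that $\Omega(\epsilon^{-1/2})$ are necessary for every method that gives equal weights to constraints with equal histories. Our algorithm is an online learner with increasing weights and one lookahead query per period. The smoothness condition that such learners normally require fails here, and we prove that it nevertheless holds along the trajectory. The same algorithm computes the capacity of a classical or classical-quantum channel with $n$ inputs in $O(\epsilon^{-1/2}\log(en/\epsilon))$ iterations, compared with $O(\epsilon^{-1}\log n)$ for the Blahut--Arimoto method. It also computes $\ell_p$ Lewis weights to high precision with $O(\sqrt p\,\log^2(np/\epsilon))$ leverage score computations once $p$ is at least logarithmic in $n/\epsilon$.
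\end{abstract}

\section{Introduction}\label{sec:intro}

Let $a_1,\ldots,a_n$ be nonzero vectors that span $\R^d$. For weights $w\in\R^n_+$, define
\[
M(w):=\sum_{i=1}^n w^{(i)}a_ia_i^\top,\qquad \sigma^{(i)}(w):=a_i^\top M(w)^{-1}a_i ,
\]
the latter whenever $M(w)$ is nonsingular. Given $\epsilon\in(0,1]$, our main problem is to
\begin{equation}\label{eqn:john}
\text{find } w\in\R^n_+ \quad\text{such that}\quad \|w\|_1=d \quad\text{and}\quad \sigma^{(i)}(w)\le 1+\epsilon \ \text{ for all } i\in[n].
\end{equation}
A solution yields an approximate John ellipsoid $Q=\{y:y^\top M(w)y\le1\}$ of the polytope $P=\{y:|a_i^\top y|\le1\ \forall i\}$, in the sense that $(1+\epsilon)^{-1/2}Q\subseteq P\subseteq\sqrt d\,Q$. In statistical terms, $w/d$ is an approximately G-optimal and D-optimal design \cite{KW60}. The numbers $w^{(i)}\sigma^{(i)}(w)$ are the \emph{leverage scores} of the reweighted vectors. One evaluation of $\sigma(w)$ takes $O(nd^2)$ arithmetic operations, and we measure cost by the number of evaluations.

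Khachiyan \cite{Kha96} solved \eqref{eqn:john} with a linear dependence on $1/\epsilon$, and Cohen, Cousins, Lee and Yang \cite{CCLY19} showed that $O(\epsilon^{-1}\log(n/d))$ evaluations suffice. Since $\sigma$ is the gradient of the concave function $\log\det M(w)$, one may hope for the accelerated rate $\epsilon^{-1/2}$. However, $\sigma$ is not Lipschitz continuous. The problem is the leading example of \emph{relatively smooth} optimization \cite{BBT17,LFN18}, where acceleration is observed in experiments \cite{HRX21} but is impossible in general \cite{DTAB22}. The computation of channel capacities is in a similar position: its standard guarantee is still the $O(\epsilon^{-1}\log n)$ iteration bound for the method of Arimoto and Blahut \cite{Ari72,Bla72}.

We approach these problems through online convex optimization (OCO). Ho-Nguyen and K{\i}l{\i}n\c{c}-Karzan \cite{HK19} observed that an OCO algorithm used inside an offline solver has two freedoms that the standard online model lacks. It may minimize a \emph{weighted regret}, with weights chosen by the designer. It may also make \emph{1-lookahead} decisions, querying the current function once before committing. They used these freedoms to speed up robust optimization and joint estimation-optimization. We use both at once, with their weights $\theta_t\propto t$ and their lookahead form of Mirror Prox, and obtain the following results.
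\begin{enumerate}[(i)]
\item Problem \eqref{eqn:john} can be solved deterministically with $O(\epsilon^{-1/2}\log(en/(d\epsilon)))$ evaluations of $\sigma$ (Theorem~\ref{thm:john}).
\item Every \emph{anonymous} method needs $\Omega(\epsilon^{-1/2})$ evaluations (Theorem~\ref{thm:lower}). This class contains our method and that of \cite{CCLY19}. Within it, the exponent of $\epsilon$ is therefore settled.
\item The capacity of a classical or classical-quantum channel with $n$ inputs can be certified to additive accuracy $\epsilon$ in $O(\epsilon^{-1/2}\log(en/\epsilon))$ iterations of Blahut--Arimoto cost (Theorem~\ref{thm:capacity}).
\item For $p$ at least a constant multiple of $\log(np/\epsilon)$, all $\ell_p$ Lewis weights can be computed to relative accuracy $\epsilon$ with $O(\sqrt p\,\log^2(np/\epsilon))$ evaluations of $\sigma$ (Theorem~\ref{thm:lewis}).
\end{enumerate}

The lookahead analysis of \cite{HK19} needs uniformly smooth functions, and ours are not. What replaces smoothness is that, in all three problems, each partial derivative is \emph{convex} and \emph{nonincreasing}. Averaging shrinks the iterate slowly, so a partial derivative can only rise slowly. If it were large now, it would have been positive for many periods, and its coordinate would have grown beyond an a priori bound. Hence partial derivatives are never large, and the decisions grow slowly. By convexity, a partial derivative near zero then cannot fall quickly either. This is the smoothness we need. Coordinates whose partial derivative is clearly negative are suspended at no cost.

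\subsubsection*{Related Work}

Frank--Wolfe methods for \eqref{eqn:john} take $O(nd^2/\epsilon)$ operations, up to terms independent of $\epsilon$ \cite{Kha96,KY05}. The method of \cite{CCLY19} averages the iterates of the classical multiplicative algorithm \cite{STT78}. Later work lowered the cost of each iteration by sketching and lazy updates \cite{CLSYZ22,WY24}, while keeping an iteration count of order $1/\epsilon$. Linear or faster rates are known with instance-dependent constants \cite{AST08,Li26}. Interior point methods depend logarithmically on $1/\epsilon$ \cite{KT93,Ans02}, but their iteration counts are polynomial in the dimension. They remain preferable for very small $\epsilon$.

Hanzely, Richt\'arik and Xiao \cite{HRX21} report $O(1/T^2)$ convergence of accelerated Bregman methods on D-optimal design, certified after the run. The lower bound of Dragomir et al.\ \cite{DTAB22}, and its recent counterpart for the entropy \cite{AO26}, show that relative smoothness alone cannot explain this. Our problem class has additional structure, so those bounds do not apply to it.

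For channel capacity, the smoothing method of Sutter et al.\ \cite{SSML15} and the quantum versions of Blahut--Arimoto \cite{Nag98,RISB21} also have worst-case iteration counts of order $1/\epsilon$. For Lewis weights, Cohen and Peng \cite{CP15} gave a contraction when $p<4$. For $p\ge4$, Fazel et al.\ \cite{FLPS22} use $O(p^3\log(np/\epsilon))$ leverage score computations, and Gribling, Sidford and Zhang \cite{GSZ26} reduced the factor $p^3$ to $p^2$.

Several of our ingredients are known. Obtaining acceleration from weighted regret by querying gradients at running averages is due to \cite{WA18,Cut19,KLBC19}. Without suspension, our iteration is an accelerated extragradient method of the kind in \cite{DO18,KLBC19}, built on Mirror Prox \cite{Nem04}. Keeping multiplicative weights above a floor is standard \cite{HW01}. Arguments that combine monotonicity with a bound on geometric growth go back to parallel algorithms for positive linear programs \cite{LN93,You01}, and also appear in submodular maximization \cite{CQ19}. For packing and covering linear programs, width-independent methods with a $1/\epsilon$ rate are given in \cite{AO19,DK26}. The new elements here are the suspension rule and the trajectory analysis of Proposition~\ref{prop:trajectory}.

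\subsubsection*{Outline}

Section~\ref{sec:regret} defines the problem class and relates it to weighted regret. Section~\ref{sec:framework} presents and analyzes the algorithm. Sections~\ref{sec:john}, \ref{sec:capacity} and \ref{sec:lewis} treat John ellipsoids, channel capacities and Lewis weights. Section~\ref{sec:conclusion} lists what remains open.

\subsubsection*{Notation}

We write $[n]=\{1,\ldots,n\}$, $\R^n_{++}$ for the open positive orthant, $\Delta_n$ for the standard simplex, and $\one$ for the all-ones vector. Subscripts on iterates denote periods, and $x^{(i)}$ is the $i$-th coordinate of $x$. Products, powers, exponentials, maxima and inequalities of vectors are coordinatewise. A scalar compared with a vector is compared with each coordinate. Logarithms are natural, and arithmetic is exact.

\section{Weighted Regret under Diminishing Returns}\label{sec:regret}

\subsection{The Problem Class}

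All our applications amount to maximizing a function of the following kind.

\begin{assumption}\label{ass:function}
The function $\Phi:\R^n_{++}\to\R$ is concave and twice continuously differentiable, with gradient $g$. For given numbers $U,B\ge1$ and every $i\in[n]$:
\begin{enumerate}[(i)]
\item $g^{(i)}$ is convex, and $g^{(i)}(x)\ge g^{(i)}(x')$ whenever $x\le x'$.
\item $g^{(i)}(x)\le0$ whenever $x^{(i)}\ge1$.
\item Let $x\in(0,2U]^n$. Then $g^{(i)}(x)\ge-B$. If $g^{(i)}(x)\le1$, then also
\[ g^{(i)}\big(x/(1+s)\big)\le g^{(i)}(x)+3s\qquad\text{for all } s\ge0. \]
\end{enumerate}
\end{assumption}

By (ii), truncating coordinates at $1$ does not decrease $\Phi$. By concavity, $\Phi$ is bounded above on $(0,1]^n$. Thus $\Phi^*:=\sup\Phi$ is finite, and some maximizing sequence converges to a point $x^*\in[0,1]^n$. We fix such a point. Taking limits in the gradient inequality gives
\begin{equation}\label{eqn:gradient}
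\Phi^*-\Phi(x)\le\la g(x),x^*-x\ra\qquad\text{for all } x\in\R^n_{++}.
\end{equation}

\subsection{From Weighted Regret to Optimality Gaps}

Fix integers $T>N\ge1$. Periods are numbered $t=N+1,\ldots,T$, and $x_N$ is the starting point. For $t\ge N$, let
\[
\theta_t:=\frac tN,\qquad \Theta_t:=\frac{t(t+1)}{2N},\qquad \tau_t:=\frac{\theta_t}{\Theta_t}=\frac2{t+1}.
\]
In period $t$, a learner chooses $z_t\in\R^n_{++}$, and we set
\begin{equation}\label{eqn:averaging}
b_t:=(1-\tau_t)x_{t-1},\qquad x_t:=b_t+\tau_tz_t,\qquad \xi_t:=\theta_t\,g(x_t).
\end{equation}
Thus $\xi_t=\theta_t\nabla f_t(z_t)$ for the concave reward $f_t(z):=\Phi(b_t+\tau_tz)/\tau_t$. This reward is determined before period $t$ begins, so the learner may query it in advance. The following known lemma \cite{Cut19} bounds the gap $G_t:=\Phi^*-\Phi(x_t)$ by the weighted affine regret.

\begin{lemma}\label{lem:conversion}
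For $N<t\le T$,
\begin{align}
\la\xi_t,z_t-x_t\ra&\le\Theta_{t-1}G_{t-1}-\Theta_tG_t+\theta_tG_t,\label{eqn:conv1}\\
\Theta_tG_t-\Theta_{t-1}G_{t-1}&\le\la\xi_t,x^*-z_t\ra.\label{eqn:conv2}
\end{align}
\end{lemma}
\begin{proof}
We have $\Theta_t=\Theta_{t-1}+\theta_t$ and $\theta_t(z_t-x_t)=\Theta_{t-1}(x_t-x_{t-1})$. By concavity,
\[
\la\xi_t,z_t-x_t\ra=\Theta_{t-1}\la g(x_t),x_t-x_{t-1}\ra\le\Theta_{t-1}(G_{t-1}-G_t),
\]
which is \eqref{eqn:conv1}. Combining it with $\theta_tG_t\le\la\xi_t,x^*-x_t\ra$, which follows from \eqref{eqn:gradient}, gives \eqref{eqn:conv2}.
\end{proof}

Since $\Theta_T$ is of order $T^2/N$, we obtain an accelerated rate if the weighted regret stays bounded while the weights grow.

\section{An Algorithmic Framework with Lookahead}\label{sec:framework}

\subsection{Proximal Setup and Algorithm}

We use the Bregman distance of the entropy on the orthant,
\[
V_v(u):=\sum_{i=1}^n\Big(u^{(i)}\log\frac{u^{(i)}}{v^{(i)}}-u^{(i)}+v^{(i)}\Big)\ge0,\qquad u\in\R^n_+,\ v\in\R^n_{++},
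\]
with $0\log0=0$. Expanding $V_{v/2}(u)\ge0$ shows that
\begin{equation}\label{eqn:mass}
\|v\|_1\le2V_v(u)+2\|u\|_1.
\end{equation}
The parameters are as follows. We make no attempt to optimize constants.

\begin{assumption}\label{ass:parameters}
We have $\beta=1/20$, $\delta\in(0,1]$, $U\ge T+1$ and $L:=\log(U/\delta)$. The integers $N$ and $T$ satisfy $N\ge12000L$ and $T\ge2N$, and $T$ is even. The starting point satisfies $x_N\in[\delta,U]^n$ and $g(x_N)\le\beta/2$.
\end{assumption}

\begin{algorithm}[ht]
\caption{Weighted Mirror Prox with Suspension}\label{alg:main}
\begin{algorithmic}
\STATE {\bf input:} starting point $x_N$, horizon $T$, floor $\delta$.
\STATE {\bf output:} sequence $\{x_t\}_{t=N+1}^T$.
\STATE $v_{N+1}:=x_N$, \quad $\xi_N:=g(x_N)$, \quad $J_{N+1}:=\{i:\xi_N^{(i)}<-\beta\}$.
\FOR{$t=N+1,\ldots,T$}
\STATE $b_t:=(1-\tau_t)x_{t-1}$.
\STATE $\hat v_t^{(i)}:=\delta$ for $i\in J_t$, and $\hat v_t^{(i)}:=v_t^{(i)}$ for $i\notin J_t$.
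\STATE $\eta_t^{(i)}:=0$ for $i\in J_t$, and $\eta_t^{(i)}:=\theta_t\,g^{(i)}(b_t+\tau_t\hat v_t)$ for $i\notin J_t$. \hfill (lookahead)
\STATE $z_t:=\hat v_t\exp(\eta_t)$, \quad $x_t:=b_t+\tau_tz_t$, \quad $\xi_t:=\theta_t\,g(x_t)$. \hfill (decision)
\STATE $v_{t+1}:=\max\{\delta,\ v_t\exp(\xi_t)\}$.
\STATE $J_{t+1}:=\{i:\xi_t^{(i)}<-\beta\}\cup\{i\in J_t:v_{t+1}^{(i)}>\delta\}$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

We call the coordinates in $J_t$ \emph{suspended}. A coordinate is suspended when its weighted partial derivative drops below $-\beta$. It is played at the floor $\delta$ at least until $v^{(i)}$ has itself come down to the floor. Each period evaluates $g$ twice and takes $O(n)$ further operations.

\begin{remark}
Apart from the floor and the suspension rule, Algorithm~\ref{alg:main} is the method of \cite[Algorithm 2, Theorem 4]{HK19} applied to the rewards $f_t$. If $g$ were Lipschitz continuous, then $\theta_t\nabla f_t$ would have a Lipschitz constant proportional to $\theta_t\tau_t\le2/N$, and the argument given there would bound the regret. In our setting, the curvature of $\theta_tf_t$ relative to the entropy can grow with $\theta_t$ at points $z$ that are much larger than $x_{t-1}$ in some coordinates.
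\end{remark}

\subsection{Exploiting Monotone and Convex Partial Derivatives}

Put $\kappa:=7/N$ and $m:=\lfloor N/280\rfloor$. Since $L\ge1$, Assumption~\ref{ass:parameters} gives
\begin{equation}\label{eqn:window}
\kappa\le\beta/10,\qquad m\kappa\le\beta/2,\qquad m\beta/2\ge L.
\end{equation}
We set $z_N:=x_N$ and $b_N:=(1-\tau_N)x_N$, so that $x_t=b_t+\tau_tz_t$ also holds for $t=N$. We define $\hat v_{T+1}$ by the same rule as the other $\hat v_t$.

\begin{proposition}\label{prop:trajectory}
Suppose Assumptions~\ref{ass:function} and \ref{ass:parameters} hold. For $N\le t\le T$:
\begin{enumerate}[(a)]
\item $\xi_t\le\beta$ and $\theta_tg(b_t)\le\beta+\kappa$.
\item $v_{t+1}\in[\delta,U]^n$ and $z_t,x_t\in[\delta/2,2U]^n$.
\item $\hat v_{t+1}\le e^{7\beta}z_t$.
\end{enumerate}
For $N<t\le T$, in addition:
\begin{enumerate}[(a)]
\setcounter{enumi}{3}
\item $\xi_t\le\theta_tg(b_t)\le\xi_{t-1}+\kappa$.
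\item $\hat v_t,z_t\le2z_{t-1}$. Moreover, for all $i\notin J_t$ and all $0\le z\le2z_{t-1}$,
\[ -6\beta\le\theta_t\,g^{(i)}(b_t+\tau_tz)\le2\beta. \]
\item $\xi_t^{(i)}\le0$ for all $i\in J_t$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $t$. Note that $1-\tau_t=1/(1+s)$ for $s=2/(t-1)$. For $t=N$, Assumption~\ref{ass:function}(iii) gives $g(b_N)\le\beta/2+6/(N-1)\le\beta+\kappa$, and the other claims are immediate. Let $t>N$, and suppose that all claims hold for earlier periods.

\emph{Proof of (d).} We have $g(x_{t-1})\le\beta$ and $x_{t-1}\le2U$. Assumption~\ref{ass:function}(iii) and $t-1\ge N$ give
\[
\theta_tg(b_t)\le\frac t{t-1}\,\xi_{t-1}+\frac{6t}{N(t-1)}\le\xi_{t-1}+\frac\beta N+\frac6N\Big(1+\frac1N\Big)\le\xi_{t-1}+\kappa.
\]
Also, $x_t\ge b_t$ implies $\xi_t\le\theta_tg(b_t)$. This proves (d) and the second part of (a).

\emph{Proof of (e).} Let $i\notin J_t$, so that $\xi_{t-1}^{(i)}\ge-\beta$. The function
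\[ h(s):=\theta_{t-1}\,g^{(i)}(b_{t-1}+s\tau_{t-1}z_{t-1}),\qquad s\ge0, \]
is convex, with $h(0)\le\beta+\kappa$ and $h(1)\ge-\beta$. Hence $h(3)\ge3h(1)-2h(0)\ge-5\beta-2\kappa$. For $0\le z\le2z_{t-1}$ we have
\[ b_t\le b_t+\tau_tz\le x_{t-1}+2\tau_{t-1}z_{t-1}=b_{t-1}+3\tau_{t-1}z_{t-1}. \]
By monotonicity,
\[
-6\beta\le-\frac t{t-1}(5\beta+2\kappa)\le\theta_tg^{(i)}(b_t+\tau_tz)\le\beta+\kappa\le2\beta.
\]
Claim (c) for period $t-1$ gives $\hat v_t\le e^{7\beta}z_{t-1}\le2z_{t-1}$. Therefore
\begin{equation}\label{eqn:eta}
-6\beta\le\eta_t\le2\beta,
\end{equation}
and $z_t\le e^{9\beta}z_{t-1}\le2z_{t-1}$. This proves (e).

\emph{Proof of (f).} Let $i\in J_t$, and let $s\in\{N,\ldots,t-1\}$ be the last period with $\xi_s^{(i)}<-\beta$. Suppose that $\xi_t^{(i)}>0$. By (d) and \eqref{eqn:window}, we have $\xi_{s+k}^{(i)}<-\beta/2$ whenever $0\le k\le m$ and $s+k\le t$. Thus $s+m<t$, and
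\[ v_{s+m+1}^{(i)}\le\max\{\delta,\ Ue^{-m\beta/2}\}=\delta. \]
By the choice of $s$, we have $\xi^{(i)}_{s'}\ge-\beta$ for $s+m\le s'<t$. So $i\notin J_{s+m+1}$, and $i$ is not suspended again up to period $t$. This contradicts $i\in J_t$.

\emph{Proof of (b).} By \eqref{eqn:eta} and $\hat v_t\in[\delta,U]^n$, we have $e^{-6\beta}\delta\le z_t\le e^{2\beta}U$. This bounds $z_t$, and hence also the convex combination $x_t$. Next, suppose that $v_{t+1}^{(i)}>v_t^{(i)}$. Then $\xi_t^{(i)}>0$, so $i\notin J_t$ by (f), and $x_t^{(i)}<1$ by Assumption~\ref{ass:function}(ii). It follows that $z_t^{(i)}<1/\tau_t=(t+1)/2$. Using $\xi_t\le2\beta$ and \eqref{eqn:eta},
\[ v_{t+1}^{(i)}=z_t^{(i)}\exp(\xi_t^{(i)}-\eta_t^{(i)})\le e^{8\beta}z_t^{(i)}<t+1\le U. \]

\emph{Proof of (a).} Suppose that $\xi_t^{(i)}>\beta$. By (d) and \eqref{eqn:window}, we have $\xi_{t-k}^{(i)}>\beta/2$ whenever $0\le k\le m$ and $t-k\ge N$. Since $\xi_N\le\beta/2$, this forces $t-m>N$. Then
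\[ \log\frac{v_{t+1}^{(i)}}{v_{t-m}^{(i)}}\ge\sum_{k=0}^m\xi_{t-k}^{(i)}>\frac{m\beta}2\ge L, \]
which contradicts (b).

\emph{Proof of (c).} If $\hat v_{t+1}^{(i)}=\delta$, the claim follows from $z_t\ge e^{-6\beta}\delta$. Otherwise $i\notin J_{t+1}$ and $v_{t+1}^{(i)}>\delta$, which imply $i\notin J_t$. Then $\hat v_{t+1}^{(i)}=z_t^{(i)}\exp(\xi_t^{(i)}-\eta_t^{(i)})\le e^{7\beta}z_t^{(i)}$ by (a) and \eqref{eqn:eta}.
\end{proof}

\subsection{Exploiting Lookahead}

Part (e) says that the partial derivatives of $\theta_tf_t$ that matter vary little over a box containing both query points. Convexity turns this into a bound on the Hessian, which makes the lookahead accurate.

\begin{proposition}\label{prop:regret}
Suppose Assumptions~\ref{ass:function} and \ref{ass:parameters} hold. For $N<t\le T$,
\begin{equation}\label{eqn:onestep}
\|v_{t+1}\|_1-\|v_t\|_1\le\la\xi_t,z_t\ra+n\delta B\theta_t.
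\end{equation}
Consequently, for every $u\in\R^n_+$,
\begin{equation}\label{eqn:regret}
\la\xi_t,u-z_t\ra\le V_{v_t}(u)-V_{v_{t+1}}(u)+n\delta B\theta_t.
\end{equation}
\end{proposition}

\begin{proof}
Let $I:=[n]\setminus J_t$. We drop the subscript $t$ from $v,\hat v,z,\eta,\xi$. The matrix
\[ H(y):=-\theta_t\tau_t\nabla^2\Phi(b_t+\tau_ty) \]
is symmetric, and its entries are nonnegative because $g$ is nonincreasing.

Let $y$ lie on the segment from $\hat v$ to $z$. Then $e^{-6\beta}\hat v\le y\le2z_{t-1}$. For $i\in I$, the function $\phi(s):=\theta_tg^{(i)}(b_t+s\tau_ty)$ is convex, and it maps $[0,1]$ into $[-6\beta,2\beta]$ by Proposition~\ref{prop:trajectory}(e). Hence
\[ (H(y)y)^{(i)}=-\phi'(1)\le\phi(0)-\phi(1)\le8\beta. \]
The average $\bar H$ of $H(y)$ over the segment therefore satisfies
\[ (\bar H\hat v)^{(i)}\le q:=8\beta e^{6\beta}\qquad\text{for all } i\in I. \]

Put $r^{(j)}:=\exp(\eta^{(j)})-1$, so that $|r^{(j)}|\le e^{2\beta}|\eta^{(j)}|$. The vector $z-\hat v=\hat vr$ is supported on $I$, where $\hat v$ and $v$ agree. Thus $\xi^{(i)}-\eta^{(i)}=-\sum_{j\in I}\bar H_{ij}v^{(j)}r^{(j)}$ for $i\in I$. By Cauchy--Schwarz and the symmetry of $\bar H$,
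\begin{equation}\label{eqn:schur}
\sum_{i\in I}v^{(i)}(\xi^{(i)}-\eta^{(i)})^2\le q\sum_{i,j\in I}v^{(i)}\bar H_{ij}v^{(j)}(r^{(j)})^2\le q^2e^{4\beta}\sum_{j\in I}v^{(j)}(\eta^{(j)})^2.
\end{equation}

For scalars $s,s'\in[-6\beta,2\beta]$, Taylor's theorem gives
\[
e^{s}-1-se^{s'}=\big[e^{s}-e^{s'}-(s-s')e^{s'}\big]-\big[1-e^{s'}+s'e^{s'}\big]\le\frac{e^{2\beta}}2(s-s')^2-\frac{e^{-6\beta}}2(s')^2.
\]
For $i\in I$, we apply this with $s=\xi^{(i)}$ and $s'=\eta^{(i)}$, multiply by $v^{(i)}$, and sum. Since $q^2e^{12\beta}=0.16\,e^{1.2}<1$, inequality \eqref{eqn:schur} yields
\[ \sum_{i\in I}\big(v^{(i)}e^{\xi^{(i)}}-v^{(i)}-\xi^{(i)}z^{(i)}\big)\le0. \]
For $i\in I$, we have $v_{t+1}^{(i)}\le v^{(i)}e^{\xi^{(i)}}+\delta$, and $\delta\le\delta B\theta_t$. For $i\in J_t$, Proposition~\ref{prop:trajectory}(f) gives $v_{t+1}^{(i)}\le v^{(i)}$, while $-\xi^{(i)}z^{(i)}\le\delta B\theta_t$ by Assumption~\ref{ass:function}(iii). Adding these bounds proves \eqref{eqn:onestep}.

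Finally, the update of $v$ gives
\begin{equation}\label{eqn:coordinate}
\xi_t^{(i)}\le\log\big(v_{t+1}^{(i)}/v_t^{(i)}\big)\qquad\text{for all } i\in[n].
\end{equation}
Multiplying \eqref{eqn:coordinate} by $u^{(i)}$, summing over $i$, and using \eqref{eqn:onestep} proves \eqref{eqn:regret}.
\end{proof}

\subsection{Convergence Rates}

Problem \eqref{eqn:john} asks for a bound on every partial derivative, which is more than a small optimality gap. We obtain it by averaging a second time. Let
\[ S:=T/2,\qquad \bar\theta_t:=\frac{\theta_t}{\Theta_T-\Theta_S},\qquad \bar x:=\sum_{t=S+1}^T\bar\theta_tx_t. \]

\begin{theorem}\label{thm:main}
Suppose Assumptions~\ref{ass:function} and \ref{ass:parameters} hold, and let
\[ E:=N\big(\Phi^*-\Phi(x_N)\big)+V_{x_N}(x^*)+n\delta BT^2. \]
Then Algorithm~\ref{alg:main} guarantees
\begin{equation}\label{eqn:last}
\Phi^*-\Phi(x_T)\le\frac{2NE}{T^2},\qquad x_T\in[\delta/2,2U]^n,\qquad g(x_T)\le\beta/2.
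\end{equation}
Furthermore, suppose that $R$ is an upper bound on each of $\|x^*\|_1$, $\Phi^*-\Phi(x_N)$, $\frac12\|x_N\|_1$ and $n\delta BT^2$. Then, with $\mu:=N^2/T^2$,
\begin{equation}\label{eqn:average}
\Phi^*-\Phi(\bar x)\le12\mu R,\qquad g(\bar x)\le\mu,\qquad -\sum_{t=S+1}^T\bar\theta_t\la g(x_t),x_t\ra\le28\mu R.
\end{equation}
\end{theorem}

\begin{proof}
We combine \eqref{eqn:conv2} with \eqref{eqn:regret} for $u=x^*$ and sum over the periods. Since $\Theta_N\le N$ and $\Theta_T\le T^2$,
\begin{equation}\label{eqn:energy}
\Theta_tG_t+V_{v_{t+1}}(x^*)\le E\qquad\text{for } N\le t\le T.
\end{equation}
This gives the first claim of \eqref{eqn:last}. The other two follow from Proposition~\ref{prop:trajectory}(a),(b) and $\theta_T\ge2$.

Now let $R$ be as stated. As $x^*\le1$ and $x_N\ge\delta$, we have $V_{x_N}(x^*)\le LR+2R$. Hence $E+R\le2NR$. Below, all sums run over $t=S+1,\ldots,T$. We have
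\[ \Theta_T-\Theta_S\ge\frac{3T^2}{8N},\qquad \sum_t\theta_tG_t\le E\sum_t\tau_t\le2E. \]
By concavity, $\Phi^*-\Phi(\bar x)\le\sum_t\bar\theta_tG_t\le12\mu R$. By the convexity of $g^{(i)}$, \eqref{eqn:coordinate} and Proposition~\ref{prop:trajectory}(b),
\[ g^{(i)}(\bar x)\le\frac{\sum_t\xi_t^{(i)}}{\Theta_T-\Theta_S}\le\frac{8NL}{3T^2}\le\mu. \]
Lastly, we sum \eqref{eqn:onestep} and \eqref{eqn:conv1}, and then use \eqref{eqn:mass} and \eqref{eqn:energy}:
\begin{align*}
-\sum_t\la\xi_t,x_t\ra&=-\sum_t\la\xi_t,z_t\ra+\sum_t\la\xi_t,z_t-x_t\ra\\
&\le\|v_{S+1}\|_1+n\delta BT^2+\Theta_SG_S+\sum_t\theta_tG_t\ \le\ 5E+2R\ \le\ 10NR.
\end{align*}
Dividing by $\Theta_T-\Theta_S$ completes the proof.
\end{proof}

\section{Application: John Ellipsoids and Optimal Designs}\label{sec:john}

We use the following standard facts. The function $\sigma^{(i)}$ is nonincreasing and homogeneous of degree $-1$. Moreover,
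\begin{equation}\label{eqn:leverage}
x^{(i)}\sigma^{(i)}(x)\le1,\qquad \sum_{i=1}^nx^{(i)}\sigma^{(i)}(x)=d.
\end{equation}
The function $1/\sigma^{(i)}(x)=\min\{y^\top M(x)y:a_i^\top y=1\}$ is positive and concave. Hence $\log\sigma^{(i)}$ and $\sigma^{(i)}$ are both convex.

\begin{theorem}\label{thm:john}
For every $\epsilon\in(0,1]$, problem \eqref{eqn:john} can be solved deterministically with
\[ O\Big(\frac1{\sqrt\epsilon}\log\frac{en}{d\epsilon}\Big) \]
evaluations of $\sigma$ and $O(n)$ further operations per evaluation.
\end{theorem}

\begin{proof}
Let $\Phi(x):=\log\det M(x)-\|x\|_1$, so that $g=\sigma-\one$. By the facts above, Assumption~\ref{ass:function} holds with $B=1$ and any $U$. Indeed, $g^{(i)}(x/(1+s))=g^{(i)}(x)+s(1+g^{(i)}(x))$. Since $\Phi(sx)=\Phi(x)+d\log s-(s-1)\|x\|_1$, we have $\|x^*\|_1=d$. By \eqref{eqn:leverage},
\begin{equation}\label{eqn:euler}
-\la g(x),x\ra=\|x\|_1-d.
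\end{equation}

\emph{Starting point.} We run the method of \cite{CCLY19} to constant accuracy. Let $w_0:=(d/n)\one$, $w_{k+1}:=w_k\sigma(w_k)$ and $K:=1+\lfloor\log_2(n/d)\rfloor$. Let $\bar w$ be the average of $w_0,\ldots,w_{K-1}$. By \eqref{eqn:leverage}, $w_k\le1$ and $\|w_k\|_1=d$ for all $k$. By convexity,
\[ \log\sigma^{(i)}(\bar w)\le\frac1K\log\frac{w_K^{(i)}}{w_0^{(i)}}\le\log2. \]
The starting point $x_N:=2\bar w$ therefore satisfies $g(x_N)\le0$, $\|x_N\|_1=2d$ and $2d/(nK)\le x_N\le2$. By \eqref{eqn:gradient} and \eqref{eqn:euler}, $\Phi^*-\Phi(x_N)\le d$.

\emph{Parameters.} Let $\Lambda:=\log(en/(d\epsilon))$, and let $T$ be the least even integer that is at least $C\Lambda/\sqrt\epsilon$. Set $U:=T+1$, $\delta:=d/(nT^2)$ and $N:=\lceil12000L\rceil$. Then $N=O(\Lambda+\log C)$. For a large enough absolute constant $C$, we have $T\ge6N/\sqrt\epsilon$ and Assumption~\ref{ass:parameters} holds.

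\emph{Accuracy.} Theorem~\ref{thm:main} applies with $R=d$ and $\mu\le\epsilon/36$. By \eqref{eqn:average} and \eqref{eqn:euler}, we have $\sigma(\bar x)\le1+\mu$ and $\|\bar x\|_1\le(1+28\mu)d$. The output $w:=d\bar x/\|\bar x\|_1$ satisfies
\[ \sigma(w)\le(1+\mu)(1+28\mu)\le1+36\mu\le1+\epsilon. \]
The number of evaluations is at most $K+2T$.
\end{proof}

We next give a lower bound. Consider a method that knows $n$ and $d$, evaluates $\sigma$ at points $w_1,\ldots,w_T\in\R^n_{++}$, and outputs $w_{T+1}$. Call it \emph{anonymous} if, for all $t\in[T+1]$ and $i,j\in[n]$,
\[ \sigma^{(i)}(w_s)=\sigma^{(j)}(w_s)\ \text{ for all } s<t\qquad\Longrightarrow\qquad w_t^{(i)}=w_t^{(j)}. \]
Subject to this condition, the method may process its observations in any way. The method of Theorem~\ref{thm:john} is anonymous. So is every deterministic method that accesses the data only through $\sigma$ and commutes with relabelings of the vectors.

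\begin{theorem}\label{thm:lower}
For every $T\ge1$, there is an instance with $d=T+2$ and $n=2d-1$ on which no anonymous method solves \eqref{eqn:john} with $T$ evaluations, unless $\epsilon\ge\frac1{4(T+2)^2}$.
\end{theorem}

\begin{proof}
Let $e_1,\ldots,e_d$ be the standard basis. For $j<d$, group $j$ consists of the two vectors $(e_j\pm e_{j+1})/\sqrt2$. Group $d$ consists of $e_d$ alone. Suppose that each vector of group $j$ has weight $\omega_j$, and let $\omega_0:=0$. Then
\[ M(w)=\Diag(c_1,\ldots,c_d),\qquad c_j:=\omega_{j-1}+\omega_j,\qquad \|w\|_1=\sum_jc_j. \]
The value of $\sigma$ is $\frac12(1/c_j+1/c_{j+1})$ on group $j<d$, and $1/c_d$ on group $d$.

We claim that $w_t$ is constant on each group and satisfies $\omega_t=\cdots=\omega_d$. For $t=1$, this follows from anonymity. If it holds for $w_s$, then $\sigma(w_s)$ is constant on each group and takes a common value on the groups $s+1,\ldots,d$. The claim follows by induction and anonymity.

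The output thus satisfies $\omega_{d-1}=\omega_d$, that is,
\[ \frac{c_d}2=\omega_{d-1}=c_{d-1}-c_{d-2}+\cdots\pm c_1. \]
If every $c_j$ were $1$, the left side would be $1/2$ and the right side an integer. Hence $\sum_j|c_j-1|\ge1/2$.

The group weights $(1,0,1,0,\ldots)$ define a vector $w^*$ with $M(w^*)=I$ and $\|w^*\|_1=d$. If the output solves \eqref{eqn:john}, then $\sum_jc_j=d$ and
\[ \sum_j\frac1{c_j}=\tr\big(M(w_{T+1})^{-1}M(w^*)\big)=\la\sigma(w_{T+1}),w^*\ra\le(1+\epsilon)d. \]
Therefore $\sum_j(c_j-1)^2/c_j\le\epsilon d$. By Cauchy--Schwarz, $1/4\le(\sum_j|c_j-1|)^2\le\epsilon d^2$.
\end{proof}

\begin{remark}
Anonymity plays the role of the linear span condition in classical lower bounds for first-order methods. Theorem~\ref{thm:lower} does not cover methods that break symmetry at random or inspect the vectors $a_i$ directly.
\end{remark}

\section{Application: Channel Capacity}\label{sec:capacity}

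A classical-quantum channel is given by density matrices $\rho_1,\ldots,\rho_n$ on a finite-dimensional space. A discrete memoryless channel is the special case of diagonal matrices. After restricting to a subspace, we may assume that $\sum_i\rho_i$ is positive definite. Define
\[
\rho(x):=\sum_ix^{(i)}\rho_i,\qquad D(\rho\|\rho'):=\tr\rho(\log\rho-\log\rho'),\qquad \chi(\pi):=\sum_i\pi^{(i)}D(\rho_i\|\rho(\pi)).
\]
The capacity is $\chi^*:=\max_{\pi\in\Delta_n}\chi(\pi)$. Every $\pi\in\Delta_n$ provides the standard bounds
\[ \chi(\pi)\le\chi^*\le\max_iD(\rho_i\|\rho(\pi)). \]
An iteration of the Blahut--Arimoto method evaluates the vector $(D(\rho_i\|\rho(x)))_{i\in[n]}$ once. For a classical channel, this takes two matrix-vector products.

We use three known facts. The matrix logarithm is operator monotone and operator concave \cite{Bha97}. For density matrices, $D(\rho\|\rho')\ge0$. Finally, the data processing inequality \cite{Lin75} gives $D(\rho(\pi')\|\rho(\pi))\le V_\pi(\pi')$ for positive $\pi,\pi'\in\Delta_n$.

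\begin{theorem}\label{thm:capacity}
For every $\epsilon\in(0,1]$, one can deterministically find $\pi\in\Delta_n$ with
\[ \max_iD(\rho_i\|\rho(\pi))-\chi(\pi)\le\epsilon \]
using $O(\epsilon^{-1/2}\log(en/\epsilon))$ evaluations of the vector $(D(\rho_i\|\rho(x)))_{i\in[n]}$.
\end{theorem}

\begin{proof}
Consider the concave function
\[ \Phi(x):=\tr\big(\rho(x)-\rho(x)\log\rho(x)\big)+\sum_ix^{(i)}\tr\rho_i\log\rho_i. \]
Its partial derivatives $g^{(i)}(x)=D(\rho_i\|\rho(x))$ are convex and nonincreasing, and $g(sx)=g(x)-(\log s)\one$. From $\rho(x)\succeq x^{(i)}\rho_i$ and the nonnegativity of $D$ on density matrices, we get
\[ -\log\|x\|_1\le g^{(i)}(x)\le-\log x^{(i)}. \]
So Assumption~\ref{ass:function} holds with $B=\log(2nU)$ for any $U\ge2$. For $s>0$ and positive $\pi\in\Delta_n$, direct computation gives
\begin{equation}\label{eqn:cap}
\Phi(s\pi)=s\big(\chi(\pi)+1-\log s\big)\le e^{\chi(\pi)},\qquad -\la g(x),x\ra=\|x\|_1-\Phi(x).
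\end{equation}
Equality holds in the first relation exactly when $s=e^{\chi(\pi)}$. Hence $\Phi^*=\|x^*\|_1=e^{\chi^*}=:R$, and $R\ge1$.

\emph{Starting point.} We average a few Blahut--Arimoto iterates. Let $w_0:=\one/n$, $w_{k+1}:=w_k\exp(g(w_k))$ and $K:=1+\lfloor\log_2n\rfloor$. Let $\bar w$ be the average of $w_0,\ldots,w_{K-1}$. All $w_k$ are at most $1$, so convexity gives $g(\bar w)\le K^{-1}\log n\le\log2$.

Write $w_k=s_k\pi_k$ with $\pi_k\in\Delta_n$. Then $w_{k+1}=\pi_k\exp(g(\pi_k))$, and so
\[
\log s_{k+1}=\la\pi_{k+1},g(\pi_k)\ra-V_{\pi_k}(\pi_{k+1})=\chi(\pi_{k+1})+D(\rho(\pi_{k+1})\|\rho(\pi_k))-V_{\pi_k}(\pi_{k+1})\le\chi(\pi_{k+1}).
\]
Also $\log s_0=0\le\chi(\pi_0)$. By \eqref{eqn:cap}, $\|w_k\|_1\le R$ and $\Phi(w_k)\ge\|w_k\|_1$ for all $k$. Both inequalities pass to $\bar w$. Thus $x_N:=2\bar w$ satisfies $g(x_N)\le0$, $\|x_N\|_1\le2R$, $2/(nK)\le x_N\le2$, and
\[ \Phi(x_N)=2\Phi(\bar w)-2\|\bar w\|_1\log2\ge0. \]

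\emph{Parameters.} Let $T$ be the least even integer that is at least $C\epsilon^{-1/2}\log(en/\epsilon)$. Set $U:=T+1$, $\delta:=1/(nBT^2)$ and $N:=\lceil12000L\rceil$. For a large enough absolute constant $C$, we have $T\ge8N/\sqrt\epsilon$ and Assumption~\ref{ass:parameters} holds. These choices do not require knowledge of $R$.

\emph{Accuracy.} Theorem~\ref{thm:main} applies with $\mu\le\epsilon/64$. Let $\pi:=\bar x/\|\bar x\|_1$. By \eqref{eqn:average} and \eqref{eqn:cap},
\[ e^{\chi(\pi)}\ge\Phi(\bar x)\ge(1-12\mu)R,\qquad \|\bar x\|_1\le(1+28\mu)R. \]
The first inequality gives $\chi(\pi)\ge\chi^*-24\mu$. The second gives
\[ D(\rho_i\|\rho(\pi))=g^{(i)}(\bar x)+\log\|\bar x\|_1\le\chi^*+29\mu\qquad\text{for all } i. \]
The two bounds differ by $53\mu\le\epsilon$.
\end{proof}

\section{Application: Lewis Weights}\label{sec:lewis}

We return to the vectors $a_1,\ldots,a_n$. For $p\ge4$, their $\ell_p$ Lewis weights form the unique vector $\ell\in\R^n_{++}$ with $\ell^{2/p}=\sigma(\ell^{1-2/p})$; see \cite{Lew78,CP15}. The associated objective is strongly concave relative to the entropy, with modulus of order $1/p$. Restarting Algorithm~\ref{alg:main} therefore gives linear convergence.

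\begin{theorem}\label{thm:lewis}
There is an absolute constant $C'$ with the following property. Let $\epsilon\in(0,1]$, $p\ge4$ and $\Lambda:=\log(np/\epsilon)$. If $p\ge C'\Lambda$, then one can deterministically find $w$ with $(1-\epsilon)\ell\le w\le(1+\epsilon)\ell$ using $O(\sqrt p\,\Lambda^2)$ evaluations of $\sigma$.
\end{theorem}

\begin{proof}
Let $\alpha:=2/(p-2)$. As in \cite{FLPS22}, consider
\[ \Phi(x):=\log\det M(x)-\frac1{1+\alpha}\sum_i(x^{(i)})^{1+\alpha},\qquad g(x)=\sigma(x)-x^\alpha. \]
The point $x^*:=\ell^{1-2/p}$ satisfies $g(x^*)=0$, and $x^*\le1$ by \eqref{eqn:leverage}. Let $\lambda_1,\ldots,\lambda_d$ be the eigenvalues of $M(x^*)^{-1}M(x)$. Expanding $\Phi$ around $x^*$ gives
\begin{equation}\label{eqn:expand}
\Phi^*-\Phi(x)=\sum_{j=1}^d(\lambda_j-1-\log\lambda_j)+\sum_{i=1}^nQ\big(x^{(i)},(x^*)^{(i)}\big),\qquad Q(y,u):=\int_u^y(s^\alpha-u^\alpha)\,ds.
\end{equation}
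All terms on the right are nonnegative.

\emph{Parameters.} Let $T$ be the least even integer that is at least $C\sqrt p\,\Lambda$. Set
\[
\zeta:=\Big(\frac\epsilon{4p}\Big)^2,\qquad K:=\Big\lceil\log_2\frac{2n}\zeta\Big\rceil,\qquad \delta_k:=\frac{2^{-k}\zeta}{32nT},\qquad U_k:=2^k(T+1).
\]
Let $\bar L:=\log(2U_K/\delta_K)$ and $N:=\lceil12000\bar L\rceil$. Since $\bar L=O(\Lambda+\log C)$, we can fix $C$ so that $T\ge3N/\sqrt\alpha$. We then fix $C'$ so that $\alpha\bar L\le1$. It follows that $\alpha\le1/2$, and that $1/e\le s^\alpha\le e$ for $s\in[\delta_K,2U_K]$.

Assumption~\ref{ass:function} holds with $B=3$ and any $U\le U_K$. Parts (i) and (ii) and the bound $g\ge-B$ are immediate. For the rest of (iii), note that
\[ g^{(i)}(x/(1+s))-g^{(i)}(x)\le s\big(\sigma^{(i)}(x)+\alpha(x^{(i)})^\alpha\big). \]
If $x^{(i)}\le1$ and $g^{(i)}(x)\le1$, the factor in parentheses is at most $2+\alpha$. If $1<x^{(i)}\le2U$, it is at most $1+\alpha e$. Both are at most $3$.

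\emph{Strong concavity.} Let $\delta\in[\delta_K,1]$, $y\ge\delta$ and $u\in(0,1]$. We claim that the scalar Bregman distance $V_y(u)=\int_u^y\frac{s-u}s\,ds$ satisfies
\begin{equation}\label{eqn:strong}
V_y(u)\le\frac{22\bar L}\alpha\,Q(y,u)+\delta.
\end{equation}
Suppose first that $y\ge u$. The range $s\le\delta$ contributes at most $\delta$ to $V_y(u)$. For $s\ge\max\{\delta,u\}$, concavity of $s^\alpha$ gives
\[ s^\alpha-u^\alpha\ge\alpha s^{\alpha-1}(s-u)\ge\frac\alpha e\cdot\frac{s-u}s. \]
This proves \eqref{eqn:strong} in this case. Suppose next that $y<u$. Concavity now gives $Q(y,u)\ge\frac\alpha{2e}(u-y)^2/u$. If $y\ge u/2$, then $V_y(u)\le(u-y)^2/u$. If $y<u/2$, then $V_y(u)\le u\bar L\le4\bar L(u-y)^2/u$. Since $8e\le22$, the claim follows.

\emph{Restarts.} Start from $\one$. It satisfies $g(\one)\le0$, and $\Phi^*-\Phi(\one)\le n$ by \eqref{eqn:gradient}. For $k=1,\ldots,K$, run Algorithm~\ref{alg:main} with $\delta=\delta_k$ and $U=U_k$, starting from the last iterate of the previous run. By \eqref{eqn:last}, Assumption~\ref{ass:parameters} holds for each run. Let $\Gamma_k$ be the optimality gap after $k$ runs. By \eqref{eqn:expand} and \eqref{eqn:strong}, run $k$ has
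\[ E\le\frac{2N}\alpha\,\Gamma_{k-1}+4n\delta_kT^2. \]
Hence \eqref{eqn:last} gives
\[ \Gamma_k\le\frac{4N^2}{\alpha T^2}\,\Gamma_{k-1}+8Nn\delta_k\le\frac{\Gamma_{k-1}}2+\frac\zeta4, \]
and so $\Gamma_K\le2^{-K}n+\zeta/2\le\zeta$.

\emph{Output.} Let $x$ be the final iterate. For all real $r$, we have $e^r-1-r\ge\min\{r^2,1\}/4$. So \eqref{eqn:expand} gives $|\log\lambda_j|\le2\sqrt\zeta=\epsilon/(2p)$ for all $j$. Each $\sigma^{(i)}(x)$ is therefore within a factor $e^{\epsilon/(2p)}$ of $\sigma^{(i)}(x^*)=(\ell^{(i)})^{2/p}$. The vector $w:=\sigma(x)^{p/2}$ is then within a factor $e^{\epsilon/4}$ of $\ell$. The number of evaluations is $O(KT)=O(\sqrt p\,\Lambda^2)$.
\end{proof}

\begin{remark}
For $4\le p<C'\Lambda$, the $O(p^3\Lambda)$ bound of \cite{FLPS22} is already $O(\Lambda^4)$, and we do not improve on the known results. Together, the two methods compute Lewis weights with $O(\sqrt p\,\Lambda^2+\Lambda^4)$ evaluations for every $p\ge4$.
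\end{remark}

\section{Conclusion}\label{sec:conclusion}

We have shown that increasing weights and a single lookahead query give accelerated rates, with only logarithmic dependence on the dimension, for concave functions whose partial derivatives satisfy Assumption~\ref{ass:function}. This reduces the number of leverage score computations for the John ellipsoid from order $1/\epsilon$ to order $1/\sqrt\epsilon$, up to a logarithmic factor. That exponent is optimal for anonymous methods. The same argument accelerates the computation of channel capacities and of Lewis weights for large $p$.

Several questions remain. A logarithmic factor separates Theorems~\ref{thm:john} and \ref{thm:lower}, and we have no lower bound for methods that are not anonymous. Our analysis uses exact gradients, so combining it with sketching or lazy updates requires further work. Our constants are far larger than one would use in practice. Finally, Proposition~\ref{prop:trajectory} argues one coordinate at a time, and we do not know how to extend it to problems whose variable is a density matrix.

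\end{document}
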